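# Minimax Estimation of Multivariate Diffusions from High to Low Frequency: A Multi-Scale Approach

Claude

*Autonomous unpublished manuscript*

**Abstract.** A diffusion in $d\ge2$ dimensions, with periodic coefficients of Hölder smoothness $s>2$, is observed $n$ times at spacing $\Delta$. For fixed $\Delta$, optimal rates for the coefficients have to our knowledge been available only in dimension one. We determine them in higher dimensions, together with the transition to high frequency. With $\ell=\log n$, the minimax sup-norm risks are of order

$$\Big(\frac{\ell}{n}\Big)^{\frac{s}{2s+d}}+\Big(\frac{\Delta^2\ell}{n}\Big)^{\frac{s}{2s+d+4}}\qquad\text{and}\qquad\Big(\frac{\ell}{n\Delta}\Big)^{\frac{s}{2s+d}}+\Big(\frac{\Delta\ell}{n}\Big)^{\frac{s}{2s+d+4}}$$

for the diffusion matrix and the drift, respectively. This holds for general diffusions when $\Delta$ is below a fixed constant, and for reversible diffusions at any bounded $\Delta$. The estimator combines conditional moments at many lags, with weights of the kind used by Zhang (2006) to cancel microstructure noise.

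*Key words and phrases:* diffusion matrix, discrete observation, drift, low frequency data, minimax rate, multi-scale estimator, reversibility.

## 1 Introduction

We ask how well a multivariate diffusion can be recovered when the observations are too far apart to resolve its path.

Let $X$ solve

$$dX_t=b(X_t)\,dt+a(X_t)^{1/2}\,dW_t$$

in $\mathbb R^d$, where $a$ and $b$ have period one in each coordinate, as in the periodic setting of Nickl and Ray (2020). The data are $X_0,X_\Delta,\dots,X_{n\Delta}$. The unknown is $\theta=(\theta_1,\theta_2)=(b,a)$. We write

$$L_\theta=b\cdot\nabla+\tfrac12\,a:\nabla^2$$

for the generator and $P_t$ for its semigroup.

Earlier methods fall into two families. The first regresses increments and squared increments on the current position. It is optimal when $\Delta$ shrinks quickly. See Hoffmann (1999) and Comte, Genon-Catalot and Rozenholc (2007) for $d=1$, and Hoffmann and Ray (2025) for an isotropic diffusivity in any dimension under $n\Delta^2\to0$. At fixed $\Delta$ these regression estimators are inconsistent.

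The second family keeps $\Delta$ fixed and uses the spectrum of $P_\Delta$ (Hansen, Scheinkman and Touzi, 1998). For reflected scalar diffusions, Gobet, Hoffmann and Reiß (2004) found the minimax $L^2$ rates. They are $n^{-s/(2s+3)}$ for a diffusion coefficient of smoothness $s$, and $n^{-(s-1)/(2s+3)}$ for a drift of smoothness $s-1$. Chorowski (2018) gave a scalar volatility estimator that is optimal at both ends of the frequency range.

For $d\ge2$, the closest results that we know are those of Nickl (2024) and Alberti, Barnes, Jambhale and Nickl (2025). They treat generators $\nabla\cdot(f\nabla)$ with scalar $f$ on bounded domains, and obtain rates for $f$ without matching lower bounds. We know of no minimax rate for the coefficients at fixed $\Delta$ in dimension $d\ge2$, nor for the range between low and high frequency.

This paper supplies both. Put $\ell=\log n$ and, for $j=1,2$,

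$$h_j=\max\Big\{\Big(\frac{\Delta^{j-2}\ell}{n}\Big)^{\frac1{2s+d}},\ \Big(\frac{\Delta^{j}\ell}{n}\Big)^{\frac1{2s+d+4}}\Big\},\qquad r_j=h_j^s. \tag{1}$$

Theorems 3 and 4 show that $r_j$ is the minimax rate for $\theta_j$. Three features stand out.

- The high frequency rate for $a$ persists exactly up to $\Delta\asymp(\ell/n)^{2/(2s+d)}$.
- At fixed $\Delta$ the exponent for $a$ is $s/(2s+d+4)$, although the scalar theory suggests $s/(2s+d+2)$. The loss comes from divergence-free perturbations of $a$, which are constant when $d=1$.
- Reversibility is not needed for any fixed $\Delta$ below a constant $\Delta_0$.

The central device comes from Zhang (2006): treat the moments at different lags as a family of measurements, and impose linear conditions on their weights to separate a slope from an offset. Several other ideas are also borrowed. Stanton (1997) combined a few lags to reduce discretization bias as $\Delta\to0$. The use of reversibility to pass from $P_\Delta$ to $L_\theta$ goes back to Hansen and Scheinkman (1995). Recovering coefficients pointwise from several solutions of an equation follows Bal and Uhlmann (2013). Computing a bias under a candidate parameter is the principle of indirect inference (Gouriéroux, Monfort and Renault, 1993).

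Section 2 motivates the method. Section 3 bounds the sampling error, and Section 4 constructs the weights and bounds the discretization error. Sections 5 and 6 give the upper and lower bounds. Proofs are in Section 8.

Throughout, $\|\cdot\|$ is the supremum norm and $\|\cdot\|_\sigma$ is the Hölder norm of order $\sigma$.

**Assumption 1** (The process). Fix $d\ge2$, a non-integer $s>2$, $R>0$ and $\lambda_0\in(0,1)$. The class $\Theta$ consists of the periodic pairs $(b,a)$ with $a$ symmetric and

$$a\succeq\lambda_0I,\qquad \|b\|_s\le R,\qquad\|a-I\|_s\le R.$$

The starting point $X_0\in[0,1)^d$ has the invariant density $\mu$ of $X$ on the torus $\mathbb T^d$. The subclass $\Theta_{\rm rev}$ consists of those $\theta$ for which $L_\theta$ is self-adjoint in $L^2(\mathbb T^d,\mu)$.

**Assumption 2** (The sampling). We have $n^{-\gamma}\le\Delta\le\Delta_1$, where $0<\gamma<2s/(2s+d)$ and $\Delta_1\ge1$ are fixed.

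The lower restriction on $\Delta$ ensures that the path covers the torus finely enough. Both changes of regime in (1) lie inside the permitted range once $\gamma>2/(2s+d)$. Constants $c,C$ depend only on the fixed quantities above, unless a subscript shows further dependence.

## 2 Motivation: Combining the Lags

Consider the conditional moments of the increments,

$$M_1(t,x)=E_x(X_t-x),\qquad M_2(t,x)=E_x(X_t-x)(X_t-x)^\top .$$

For a vector field $v$, set

$$(G_\theta v)_{kl}=b_kv_l+b_lv_k+(a\nabla v_l)_k+(a\nabla v_k)_l .$$

Both $L_\theta$ and $G_\theta$ are linear in $\theta$.

**Proposition 1.** For $\theta\in\Theta$,

$$\partial_tM_1=b+L_\theta M_1,\qquad \partial_tM_2=a+L_\theta M_2+G_\theta M_1. \tag{2}$$

For $0\le t\le1$ and $j=1,2$,

$$\|M_j(t)\|_{s+2}\le C,\qquad\|\partial_tM_j(t)\|_s\le C,\qquad\|M_j(t)\|_s\le Ct. \tag{3}$$

The connection with microstructure noise can be seen in an example. Take $a=I$ and a small drift of spatial frequency $\xi$. To first order,

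$$M_1(t)=b\,\frac{1-e^{-\beta t}}{\beta},\qquad\beta=|\xi|^2/2 .$$

If $\beta\Delta$ is small, the drift appears as a slope in the lag. If $\beta\Delta$ is large, it appears as an offset $b/\beta$, nearly the same at every lag. Fine structure in the coefficients thus behaves like Zhang's observation noise. Here, however, we want both parts. Equation (2) recovers the slow part from the slope and the fine part from spatial derivatives of the offset.

Spatial derivatives can be estimated by regression, but the time derivative must come from the lags. For a function $f$ of time, a base lag $m$ and finitely many weights $w_K$, define

$$Df=\frac1\Delta\sum_Kw_Kf(K\Delta),\qquad \mathcal Rf=f'(m\Delta)-Df .$$

Two requirements make $D$ cancel an offset and keep a slope.

**Condition 1.** $\sum_Kw_K=0$.

**Condition 2.** $\sum_KKw_K=1$.

These are Zhang's conditions, with $w_K=a_K/K$ in her notation. We need more, because all rates $\beta$ occur together. For $f(t)=e^{-\beta t}$ and $x=e^{-\beta\Delta}$,

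$$\Delta\,\mathcal Rf=x^m\log x-\sum_Kw_Kx^K. \tag{4}$$

No finite set of weights makes (4) vanish, so the discretization error is not negligible at fixed $\Delta$. Our approach is to make it a *contraction in the parameter*. We can then compute it under each candidate parameter and subtract it. A bounded number of lags suffices, so the sampling error grows only by a constant factor.

## 3 Bounds for the Sampling Error

Let $1/h$ be an integer, and divide $\mathbb T^d$ into cubes of side $h$. Let $F(x,y)$ be real and unchanged by a common integer shift of $x$ and $y$. Put $g(x)=E_xF(x,X_{K\Delta})$.

On each cube, fit a polynomial of degree $\lfloor s\rfloor+2$ by least squares to the pairs

$$\big(X_{i\Delta}\bmod 1,\ F(X_{i\Delta},X_{(i+K)\Delta})\big),\qquad0\le i\le n-K,$$

whose first entry lies in that cube. Call the result $\hat g$, and set it to zero on cubes where the fit is not unique. Its derivatives are taken within cubes. Write $\nu_h=\{\ell/(nh^d)\}^{1/2}$.

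**Proposition 2.** Fix $K$. Suppose that $h\ge\frac12n^{-1/(2s+d)}$ and that $E_x\exp(|F(x,X_{K\Delta})|/\sigma)\le2$ for all $x$. For large $n$, uniformly over $\Theta$, with probability at least $1-n^{-2}$,

$$\|\nabla^k(\hat g-g)\|\le C_Kh^{-k}\big\{\min(h^s\|g\|_s,\ h^{s+2}\|g\|_{s+2})+\sigma\nu_h\big\},\qquad k=0,1,2 .$$

The bandwidths (1) balance these terms. Directly from their definition,

$$\Delta^{j/2-1}(1+\Delta/h_j^2)\,\nu_{h_j}\le2r_j,\qquad\text{and}\qquad \Delta^{1/2}r_1\le r_2\le r_1\ \text{ if }\Delta\le1. \tag{5}$$

From now on, "bandwidth $h_j$" means a reciprocal integer in $[h_j/2,h_j]$.

## 4 A Class of Weights, and the Discretization Error

For two parameters $\theta,\theta'$, write $\delta=\theta-\theta'$, $e_j=\|\delta_j\|$ and $\|\delta\|=e_1+e_2$.

### 4.1 General diffusions

Let $\omega$ be the angle in fact (F3) of Section 8, and put $\kappa=\frac14\sin\omega$. Given an integer $J\ge1$, take $m=\lceil2J/\kappa\rceil$ and

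$$w_{m\pm k}=\pm\frac{(-1)^{k+1}(J!)^2}{k\,(J-k)!\,(J+k)!},\qquad1\le k\le J, \tag{6}$$

with all other weights zero. These central difference weights differentiate polynomials of degree $2J$ exactly. In particular they satisfy Conditions 1 and 2.

Let $\mathcal R_j(\theta)$ be the function on $\mathbb T^d$ obtained by applying $\mathcal R$ to $M_j$, computed under $\theta$.

**Theorem 1.** If $2m\Delta\le1$, then for $\theta,\theta'\in\Theta$,

$$\begin{aligned}\|\mathcal R_1(\theta)-\mathcal R_1(\theta')\|&\le C4^{-J}e_1+C_J\Delta(e_1+e_2),\\ \|\mathcal R_2(\theta)-\mathcal R_2(\theta')\|&\le C4^{-J}e_2+C_J(\Delta e_2+\Delta^{1/2}e_1).\end{aligned}$$

### 4.2 Reversible diffusions

Now let $\Delta\in[\Delta_0,\Delta_1]$ for some $\Delta_0>0$. Constants in this subsection may depend on $\Delta_0$. Two moments need no longer determine $\theta$ through (2), so we use the equations $\partial_tP_t\varphi=L_\theta P_t\varphi$ for several test functions $\varphi$.

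**Lemma 1.** There are a finite set $\mathcal T$ of real trigonometric polynomials and a constant $C_0$ with the following property. For all $\theta\in\Theta$, $\Delta\in[\Delta_0,\Delta_1]$, $x\in\mathbb T^d$, vectors $u$ and symmetric matrices $V$,

$$|u|+|V|\le C_0\max_{\varphi\in\mathcal T}\big|(u\cdot\nabla+\tfrac12V:\nabla^2)P_{5\Delta}\varphi(x)\big| .$$

Take $m=5$. Given $\eta>0$, choose a polynomial $q$ such that

$$\varrho(x)=x^3\log x-q(x)\qquad\text{satisfies}\qquad\|\varrho\|_{C^2[0,1]}\le\eta,\quad\varrho(1)=\varrho'(1)=0 .$$

To find $q$, approximate the second derivative uniformly and integrate twice from $1$. Define the weights by

$$\sum_Kw_Kx^K=x^2q(x). \tag{7}$$

Conditions 1 and 2 hold, and (4) equals $x^2\varrho(x)$. Let $\mathcal R_\varphi(\theta)$ be the result of applying $\mathcal R$ to $t\mapsto P_t\varphi$.

**Theorem 2.** For $\theta,\theta'\in\Theta_{\rm rev}$ and $\varphi\in\mathcal T$,

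$$\|\mathcal R_\varphi(\theta)-\mathcal R_\varphi(\theta')\|\le C_1\eta\,\|\delta\|,$$

where $C_1$ does not depend on $\eta$.

The use of many lags is what makes this work. It lets $\eta$ be arbitrarily small while the base lag, and hence $C_0$, stays fixed.

## 5 Overall Rates for the Multi-Scale Estimator

Estimate each $M_j(K\Delta)$ and each $P_{K\Delta}\varphi$ as in Section 3, and mark the estimates with hats.

**For $\Delta\le\Delta_0$**, use the weights (6). For a candidate $\vartheta\in\Theta$, form

$$\begin{aligned}Q_1(\vartheta)&=\vartheta_1+L_\vartheta\hat M_1(m\Delta)-D\hat M_1-\mathcal R_1(\vartheta),\\ Q_2(\vartheta)&=\vartheta_2+L_\vartheta\hat M_2(m\Delta)+G_\vartheta\hat M_1(m\Delta)-D\hat M_2-\mathcal R_2(\vartheta).\end{aligned}$$

All regressions in $Q_j$ use bandwidth $h_j$. The criterion is $\max_j\|Q_j(\vartheta)\|/r_j$.

**For $\Delta_0<\Delta\le\Delta_1$**, use the weights (7) and bandwidth $h_2$. For $\vartheta\in\Theta_{\rm rev}$, form

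$$Q_\varphi(\vartheta)=L_\vartheta\widehat{P_{5\Delta}\varphi}-\frac1\Delta\sum_Kw_K\widehat{P_{K\Delta}\varphi}-\mathcal R_\varphi(\vartheta).$$

The criterion is $\max_{\varphi\in\mathcal T}\|Q_\varphi(\vartheta)\|/r_2$.

In either case, let $\hat\theta$ bring the criterion within $1$ of its infimum. By Theorems 1 and 2 the criterion is continuous in the supremum norm. We may therefore choose $\hat\theta$ measurably from a countable dense set.

**Theorem 3.** Make Assumptions 1 and 2. There are $J$ and $\Delta_0>0$, depending only on $(d,s,R,\lambda_0)$, and there is $\eta>0$, such that the following holds for large $n$ and $j=1,2$.

(i) If $\Delta\le\Delta_0$, then $\sup_{\theta\in\Theta}E_\theta\|\hat\theta_j-\theta_j\|\le Cr_j$.

(ii) If $\Delta_0<\Delta\le\Delta_1$, then $\sup_{\theta\in\Theta_{\rm rev}}E_\theta\|\hat\theta_j-\theta_j\|\le Cr_j$.

In particular, for any fixed $\Delta\le\Delta_0$, the law of the sampled chain identifies $\theta$ within $\Theta$.

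## 6 Optimality of the Rates

Fix a nonzero $\psi\in C_c^\infty((0,1)^d)$ and put $\Psi^{(1)}=\psi I$. Let $\Psi^{(2)}$ be the symmetric matrix whose only nonzero entries are

$$\Psi^{(2)}_{11}=\partial_2^2\psi,\qquad\Psi^{(2)}_{22}=\partial_1^2\psi,\qquad\Psi^{(2)}_{12}=\Psi^{(2)}_{21}=-\partial_1\partial_2\psi .$$

Its rows have zero divergence. Let $\mathsf A=\sum_k\partial_k^2$. On a grid cube of side $h\le1/2$ with corner $z_0$, define

$$H(z)=\epsilon\,(\mathsf A^2\Psi^{(j)})\big((z-z_0)/h\big),\qquad\epsilon=c_0h^{s+2-j}.$$

Set $H=0$ on the other cubes and extend periodically. Consider the generator

$$\tfrac12\nabla\cdot\big((I+H)\nabla\big). \tag{8}$$

For small $c_0$ it belongs to $\Theta_{\rm rev}$, and its invariant density is uniform. If $j=1$, then $\|b\|\asymp c_0h^s$. If $j=2$, then $b=0$ and $\|a-I\|\asymp c_0h^s$.

**Proposition 3.** For small $c_0$, the Kullback–Leibler divergence of the law of the data under (8) from their law under Brownian motion is at most

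$$Cn\epsilon^2h^d\min\{1,(h^2/\Delta)^j\}.$$

**Theorem 4.** Under Assumptions 1 and 2, for large $n$ and $j=1,2$,

$$\inf_{\tilde\theta_j}\ \sup_{\theta\in\Theta_{\rm rev}}E_\theta\|\tilde\theta_j-\theta_j\|\ge c\,r_j ,$$

where the infimum is over all estimators.

**Remark 1.** The lower bound for $a$ holds even if the drift and the invariant density are known. The alternatives (8) with $j=1$ have the form $\nabla\cdot(f\nabla)$, with $f$ bounded in $C^{s+1}$. Thus, in the periodic version of Nickl's model, the minimax rate for $\nabla f$ at any fixed $\Delta$ is $(\ell/n)^{s/(2s+d+4)}$.

## 7 Conclusion

Weights that separate slope from offset across lags give rate-optimal estimators of both coefficients of a multivariate diffusion. The bounds match up to constants, from rapidly shrinking $\Delta$ to fixed $\Delta$.

Several questions remain. We have not treated non-reversible diffusions with $\Delta>\Delta_0$, reflecting boundaries, smoothness $s\le2$, or adaptation to $s$. In the isotropic submodel, we have not determined the rate for $f$ itself. Finally, the estimator minimizes a criterion over a function class, and we make no claim about its computational cost.

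## 8 Proofs of Results

We use three classical facts. They hold uniformly over $\Theta$ for $0<t\le t_1$, with constants that may depend on $t_1$.

**(F1) Gaussian bounds** (Friedman, 1964, Chapters 1 and 9; Aronson, 1967). The transition density on $\mathbb R^d$ satisfies

$$|\nabla_x^kp(t,x,y)|\le Ct^{-(d+k)/2}e^{-c|x-y|^2/t},\qquad k=0,1,2 .$$

If $a\preceq\frac54I$ and $k\le1$, one may take $c=1/3$ (Friedman, Chapter 1, Section 6). For $1\le t\le t_1$, the transition density on the torus lies between two positive constants. Hence so does $\mu$.

**(F2) Schauder estimate** (Lunardi, 1995, Section 5.1; higher orders follow by differentiating the equation). If $\partial_tv=L_\theta v+F$ on the torus, with $F$ continuous, then

$$\sup_t\|v(t)\|_{s+2}\le C\big(\|v(0)\|_{s+2}+\sup_t\|F(t)\|_s\big).$$

**(F3) Analyticity** (Stewart, 1974; Lunardi, 1995, Section 3.1). For some $\omega\in(0,\pi/2)$, the semigroup on $C(\mathbb T^d)$ extends holomorphically to $|\arg t|<\omega$. Its norm there is at most $C$ for $|t|\le1$.

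From (F1) and $P_t1=1$ we get

$$\|\nabla^kP_tf\|\le Ct^{-k/2}\|f\|\quad(k\le2),\qquad\|\nabla P_tf\|+t^{1/2}\|\nabla^2P_tf\|\le C\|\nabla f\|. \tag{9}$$

Let $P'_t$ be the semigroup of $\theta'$. Duhamel's formula and (9) give

$$\|(P_t-P_t')f\|=\Big\|\int_0^tP'_{t-r}L_\delta P_rf\,dr\Big\|\le C\|\delta\|\,\|\nabla f\|. \tag{10}$$

### 8.1 Proof of Proposition 1

The functions $v=E_xX_t=x+M_1$ and $U=E_xX_tX_t^\top$ are annihilated by $\partial_t-L_\theta$. This gives the first equation in (2). For the second, write $M_2=U-xv^\top-vx^\top+xx^\top$ and use

$$L_\theta(fg)=fL_\theta g+gL_\theta f+\nabla f^\top a\nabla g .$$

Both moments are periodic in $x$ and vanish at $t=0$. Applying (F2) to $M_1$, and then to $M_2$, gives the first bound in (3). The second bound follows from (2), and the third by integration in time. ∎

### 8.2 Proof of Proposition 2

*The design.* Divide each cube into $N^d$ equal subcubes. By Markov's inequality for polynomials, we can choose a constant $N$ so that every polynomial of the fitted degree exceeds half its maximal modulus throughout some subcube.

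Split the indices into residue classes modulo $k_0=\lceil1/\Delta\rceil$. Along one class, (F1) shows that the conditional probability of falling in a given subcube lies between $ch^d$ and $Ch^d$. Compare the count with binomial variables and apply Chernoff's bound. The count lies between $cnh^d/k_0$ and $Cnh^d/k_0$, except with probability $2\exp(-cnh^d/k_0)$.

By Assumption 2, $nh^d/k_0$ is at least a positive power of $n$. So, outside an event of probability $n^{-3}$, every subcube contains between $cnh^d$ and $Cnh^d$ design points. On every cube, the Gram matrix of the monomials rescaled to that cube then has smallest eigenvalue at least $cnh^d$.

*The residuals.* Put $\xi_i=F(X_{i\Delta},X_{(i+K)\Delta})-g(X_{i\Delta})$. Let $\phi$ be a rescaled monomial, set to zero outside its cube. Along each residue class modulo $K$, the terms $\phi(X_{i\Delta})\xi_i$ are martingale differences. For $|z|\le c/\sigma$, the conditional moment generating function of such a term is at most $\exp(Cz^2\sigma^2)$, and it equals $1$ when $X_{i\Delta}$ is outside the cube.

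Use the associated exponential supermartingale with $z=\pm\nu_h/\sigma$, the bound on the counts, and a union bound. With probability at least $1-n^{-2}$, for every cube and monomial,

$$\Big|\sum_i\phi(X_{i\Delta})\xi_i\Big|\le C_K\,\sigma\,nh^d\,\nu_h .$$

*The fit.* Let $s'$ be $s$ or $s+2$. On a cube, let $\pi$ be the Taylor polynomial of $g$ of degree $\lfloor s'\rfloor$. Then

$$|\nabla^k(g-\pi)|\le Ch^{s'-k}\|g\|_{s'},\qquad k\le2 .$$

Least squares reproduces $\pi$. By the two preceding steps, the rescaled coefficients of $\hat g-\pi$ are at most $C_K(h^{s'}\|g\|_{s'}+\sigma\nu_h)$. Each derivative costs a factor $h^{-1}$, and the result follows. ∎

### 8.3 Proof of Theorem 1

Put $\tau=m\Delta$. We first record two bounds on $\mathcal R$.

Suppose that $f$ is real on the real axis and holomorphic on $S=\{|\arg t|<\omega,\ |t|<2\tau\}$. For $|t-\tau|\le J\Delta$, the disc of radius $\kappa\tau$ about $t$ lies in $S$. The error formula for the derivative of an interpolating polynomial, together with Cauchy's estimate, gives

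$$|\mathcal Rf|\le\frac{(J!)^2\Delta^{2J}}{(2J+1)!}\sup_{|t-\tau|\le J\Delta}|f^{(2J+1)}(t)|\le\Big(\frac J{\kappa m}\Big)^{2J}\frac{\sup_S|f|}{\kappa\tau}\le\frac{4^{-J}}{\kappa\tau}\sup_S|f|. \tag{11}$$

If instead $f$ is only differentiable and $f(0)=0$, then

$$|\mathcal Rf|\le C_J\sup_{t\le2\tau}|f'(t)|. \tag{12}$$

Let $N_j$ be the difference between $M_j$ under $\theta$ and under $\theta'$. By (2),

$$\partial_tN_j=L_{\theta'}N_j+\delta_j+F_j,\qquad F_1=L_\delta M_1,\qquad F_2=L_\delta M_2+G_\delta M_1+G_{\theta'}N_1,$$

where $M_1,M_2$ are computed under $\theta$. Hence

$$N_j(t)=\int_0^tP'_r\delta_j\,dr+Z_j(t),\qquad Z_j(t)=\int_0^tP'_rF_j(t-r)\,dr .$$

By (F3), the first term is holomorphic on $S$ and bounded there by $C\tau e_j$. By (11), it contributes at most $C4^{-J}e_j$ to $\mathcal RN_j$.

Since $F_j(0)=0$, we have $\partial_tZ_j=\int_0^tP'_r\,\partial_tF_j(t-r)\,dr$. By (3) and $s>2$, we have $\|\partial_tF_1\|\le C\|\delta\|$. Then (9) yields

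$$\|\partial_tZ_1\|\le Ct\|\delta\|,\qquad\|\nabla\partial_tZ_1\|\le Ct^{1/2}\|\delta\| .$$

Now $\partial_tN_1=P'_t\delta_1+\partial_tZ_1$, so

$$\|\partial_tN_1\|+\|\nabla\partial_tN_1\|\le C(t^{-1/2}e_1+e_2).$$

The same bound therefore holds for $\|\partial_tF_2\|$, and

$$\|\partial_tZ_2\|\le C(t^{1/2}e_1+te_2).$$

Applying (12) to $Z_1$ and $Z_2$ completes the proof. ∎

### 8.4 Proof of Lemma 1

The set of $(\theta,\Delta,x,u,V)$ with $|u|+|V|=1$ is compact when $\Theta$ carries the supremum norm. For smooth $\varphi$, the function $P_{5\Delta}\varphi$ is bounded in $C^{s+2}$ by (F2). It is continuous in $(\theta,\Delta)$ in the supremum norm by (10), and hence in $C^2$ by interpolation.

By a finite covering argument, it is enough to show that at each point of the compact set, some trigonometric polynomial gives a nonzero value.

Suppose not, and write $\Lambda f=(u\cdot\nabla+\frac12V:\nabla^2)f(x)$. By density and (9), $\Lambda P_{5\Delta}\varphi=0$ for every continuous $\varphi$. Replacing $\varphi$ by $P_t\varphi$ shows that $\Lambda P_t\varphi=0$ for all $t\ge5\Delta$.

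The map $t\mapsto\Lambda P_t\varphi$ is analytic on $(0,\infty)$, by (F3), (9) and the factorization $P_t=P_rP_{t-r}$. It therefore vanishes identically. For smooth $\varphi$, (F2) and interpolation give $P_t\varphi\to\varphi$ in $C^2$ as $t\to0$. Thus $\Lambda\varphi=0$ for every smooth $\varphi$, which forces $u=0$ and $V=0$. This is a contradiction. ∎

### 8.5 Proof of Theorem 2

Write $P=P_\Delta$ and $P'=P'_\Delta$. The operator $P$ is self-adjoint on $L^2(\mu)$ with spectrum in $[0,1]$. By (4), (7) and the spectral theorem,

$$\mathcal R_\varphi(\theta)=\Delta^{-1}P\varrho(P)P\varphi .$$

Extend $\varrho$ to a function supported in $[-1,2]$ with $C^2$ norm at most $C\eta$. Write $\varrho(x)=\int e^{itx}\hat\varrho(t)\,dt$. By the Cauchy–Schwarz inequality and Plancherel's theorem,

$$\int(1+|t|)\,|\hat\varrho(t)|\,dt\le C\eta .$$

We have the identity

$$\begin{aligned}Pe^{itP}P\varphi-P'e^{itP'}P'\varphi={}&(P-P')Pe^{itP}\varphi+P'e^{itP'}(P-P')\varphi\\&+i\int_0^tP'e^{i(t-r)P'}(P-P')Pe^{irP}\varphi\,dr .\end{aligned}$$

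The two exponential groups are unitary in their respective spaces $L^2(\mu)$. Since the invariant densities are bounded above and below, both groups are uniformly bounded on $L^2(dx)$. By (F1) and $\Delta\ge\Delta_0$, the operators $P$ and $P'$ map $L^2$ boundedly into $C^1$.

Together with (10), this bounds the supremum norm of the right side by

$$C(1+|t|)\,\|\delta\|\,(\|\varphi\|+\|\nabla\varphi\|).$$

Integrate against $|\hat\varrho|$, and recall that $\mathcal T$ is finite. ∎

### 8.6 Proof of Theorem 3

*(i)* By (F1), Proposition 2 applies to each entry of $M_j(K\Delta)$ with $\sigma=C_J\Delta^{j/2}$. With (3), it gives at bandwidth $h$, for all lags used and $k\le2$,

$$\|\nabla^k(\hat M_j-M_j)\|\le C_Jh^{-k}\big\{\min(\Delta h^s,h^{s+2})+\Delta^{j/2}\nu_h\big\}. \tag{13}$$

We work on the event that (13) holds at both bandwidths. Its complement has probability $O(n^{-2})$. Since the loss is bounded, the complement contributes negligibly to the risk.

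By (2), $Q_j(\theta)$ would vanish if the estimated moments were exact. Hence (13) gives

$$\begin{aligned}\|Q_1(\theta)\|&\le C_J\big\{h_1^s+(\Delta^{-1/2}+\Delta^{1/2}h_1^{-2})\,\nu_{h_1}\big\},\\ \|Q_2(\theta)\|&\le C_J\big\{h_2^s+(1+\Delta^{1/2}h_2^{-1}+\Delta h_2^{-2})\,\nu_{h_2}\big\}.\end{aligned}$$

By (5), $\|Q_j(\theta)\|\le C_Jr_j$. By the definition of $\hat\theta$, the same bound holds for $Q_j(\hat\theta)$.

Let $\delta=\hat\theta-\theta$. Then

$$\begin{aligned}\delta_1&=Q_1(\hat\theta)-Q_1(\theta)-L_\delta\hat M_1(m\Delta)+\mathcal R_1(\hat\theta)-\mathcal R_1(\theta),\\ \delta_2&=Q_2(\hat\theta)-Q_2(\theta)-L_\delta\hat M_2(m\Delta)-G_\delta\hat M_1(m\Delta)+\mathcal R_2(\hat\theta)-\mathcal R_2(\theta).\end{aligned}$$

Since $\delta$ is bounded, (13) lets us remove the hats from the moments in the $j$th line at a cost of $C_Jr_j$. By (3), the resulting terms in $L_\delta$ and $G_\delta$ are at most $C_J\Delta\|\delta\|$. Theorem 1 now gives

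$$\begin{aligned}e_1&\le C_Jr_1+C4^{-J}e_1+C_J\Delta(e_1+e_2),\\ e_2&\le C_Jr_2+C4^{-J}e_2+C_J(\Delta e_2+\Delta^{1/2}e_1).\end{aligned}$$

Choose $J$ so that $C4^{-J}\le1/4$, and then choose $\Delta_0$ small. We obtain

$$e_1\le C(r_1+\Delta e_2),\qquad e_2\le C(r_2+\Delta^{1/2}e_1).$$

After decreasing $\Delta_0$ once more, these imply $e_1\le C(r_1+\Delta r_2)$ and $e_2\le C(r_2+\Delta^{1/2}r_1)$. By (5), $e_j\le Cr_j$.

*(ii)* In this range $r_1\asymp r_2$ and $h_2^{-2}\nu_{h_2}\le Cr_2$. Fix $\eta=1/(2C_0C_1)$, which fixes the weights. By (F2), each $P_{K\Delta}\varphi$ is bounded in $C^{s+2}$. By Proposition 2, with probability $1-O(n^{-2})$, all these functions and their first two derivatives are estimated within $Cr_2$.

As before, $\|Q_\varphi(\theta)\|$ and $\|Q_\varphi(\hat\theta)\|$ are then at most $Cr_2$. Subtracting, and using Theorem 2,

$$\|L_\delta P_{5\Delta}\varphi\|\le Cr_2+C_1\eta\|\delta\|,\qquad\varphi\in\mathcal T .$$

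Apply Lemma 1 at each $x$, with $u=\delta_1(x)$ and $V=\delta_2(x)$. Taking the supremum over $x$,

$$\max(e_1,e_2)\le Cr_2+\tfrac12\|\delta\| .$$

To absorb the last term we use a little slack: replace $\eta$ by $1/(4C_0C_1)$ in the argument above. The last term becomes $\frac14\|\delta\|\le\frac12\max(e_1,e_2)$, so $\|\delta\|\le Cr_2$. ∎

### 8.7 Proof of Proposition 3

Let $p$ and $p_0$ be the transition densities under (8) and under Brownian motion. Both are symmetric in the space variables. For a kernel $k$, set

$$\mathcal N(k)^2=\int_{[0,1]^d}\int_{\mathbb R^d}\frac{k(x,y)^2}{p_0(\Delta,x,y)}\,dy\,dx .$$

Under both laws, $X_{i\Delta}$ is uniform on the torus. By the chain rule and the $\chi^2$ bound, the divergence is at most $n\,\mathcal N\big((p-p_0)(\Delta)\big)^2$.

*A basic bound.* Let $\Gamma_t$ be the $N(0,\frac32tI)$ density. By (F1), for small $c_0$, we have $|\nabla^kp|\le Ct^{-k/2}\Gamma_t$ for $k\le1$, in either variable. The same holds for $p_0$ and every $k$.

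Let $\chi$ be the periodized indicator of the perturbed cube, and put

$$k_t(x,y)=\int\Gamma_t(x-z)\,\chi(z)\,\Gamma_{\Delta-t}(z-y)\,dz .$$

Then $k_t(x,y)\le\Gamma_\Delta(x-y)$ and $\int_{[0,1]^d}k_t(x,x+v)\,dx=h^d\Gamma_\Delta(v)$. Hence

$$\mathcal N(k_t)^2\le h^d\int\frac{\Gamma_\Delta(v)^2}{p_0(\Delta,0,v)}\,dv=Ch^d .$$

The integral is finite because $3/2<2$. Minkowski's inequality now shows that

$$|k|\le\int_0^\Delta\rho(t)\,k_t\,dt\quad\Longrightarrow\quad\mathcal N(k)\le Ch^{d/2}\int_0^\Delta\rho(t)\,dt. \tag{14}$$

Duhamel's formula reads

$$(p-p_0)(\Delta,x,y)=-\frac12\int_0^\Delta\!\!\int\nabla_zp(t,x,z)^\top H(z)\,\nabla_zp_0(\Delta-t,z,y)\,dz\,dt. \tag{15}$$

So (14) applies with $\rho=C\epsilon\{t(\Delta-t)\}^{-1/2}$. This proves the proposition with the factor $1$. Applied with any $t\le\Delta$ in place of $\Delta$, formula (15) also gives

$$|p-p_0|(t,x,y)\le C\epsilon\,\Gamma_t(x-y). \tag{16}$$

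For the other factor, split (15) as $I_1+I_2$, where $p$ is replaced by $p_0$ in $I_1$ and by $p-p_0$ in $I_2$.

*The linear term.* By symmetry, it suffices to treat $t\le\Delta/2$. The inner integral in $I_1$ has the form $\int H:Y\,dz$.

- For $j=1$, take $Y=-\frac12\nabla_zp_0(t)\otimes\nabla_zp_0(\Delta-t)$.
- For $j=2$, integrate by parts using $\operatorname{div}H=0$, and take $Y=\frac12p_0(t)\,\nabla_z^2p_0(\Delta-t)$.

In both cases,

$$|Y|+t^2|\mathsf A^2Y|\le Ct^{j/2-1}\Delta^{-j/2}\,\Gamma_t(x-z)\,\Gamma_{\Delta-t}(z-y).$$

Now $H$ is $\mathsf A^2$ applied to a matrix bounded by $C\epsilon h^4\chi$, so we may also move $\mathsf A^2$ onto $Y$. Thus (14) applies with

$$\rho(t)=C\epsilon\,t^{j/2-1}\Delta^{-j/2}\min(1,h^4/t^2).$$

The integral of $\rho$ is at most $C\epsilon(h^2/\Delta)^{j/2}$.

*The remainder.* Put $r=\Delta-t$. For $r\le h^4\Delta$, use the gradient bounds on $p$ and $p_0$. They give $\rho=C\epsilon(\Delta r)^{-1/2}$, whose integral over this range is $C\epsilon h^2$.

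For $r>h^4\Delta$, integrate by parts to move the derivative from $p-p_0$ onto $H\nabla p_0$. Use (16) and $\|\operatorname{div}H\|\le Ch^s$. This gives

$$\rho=C\epsilon\,(\epsilon r^{-1}+h^sr^{-1/2}).$$

Its integral is at most $C\epsilon h^s\log(1/h)$, and this is at most $C\epsilon h^2$ because $s>2$.

Finally, $h^2\le C(h^2/\Delta)^{j/2}$ since $\Delta\le\Delta_1$. Therefore

$$\mathcal N(I_1+I_2)\le C\epsilon h^{d/2}(h^2/\Delta)^{j/2},$$

as required. ∎

### 8.8 Proof of Theorem 4

We use Theorem 2.5 of Tsybakov (2009), in the following form. Suppose that $\theta^0,\dots,\theta^N$, with $N\ge2$, are pairwise at distance at least $\zeta$. Suppose also that each law has divergence at most $\frac1{10}\log N$ from the law under $\theta^0$. Then the minimax risk is at least $c\zeta$.

Let $\theta^0$ be Brownian motion, and let $h$ be the bandwidth $h_j$. We use one alternative for each of the $N=h^{-d}$ cubes. By Assumption 2, $\log N\ge c\ell$. There are three cases.

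1. If the second term in (1) is the larger, use (8) with the given $j$. By Proposition 3, the divergence is at most $Cc_0^2\,nh^{2s+d+4}\Delta^{-j}\le Cc_0^2\ell$.

2. If the first term is the larger and $j=2$, use (8) with $j=2$. The divergence is at most $Cc_0^2\,nh^{2s+d}\le Cc_0^2\ell$.

3. If the first term is the larger and $j=1$, take $a=I$ and $b=\nabla v$, where $v$ is the periodization of $c_0h^{s+1}\psi((\cdot-z_0)/h)$. This diffusion is reversible, with $\mu\propto e^{2v}$. By Girsanov's theorem, the divergence of the whole path, including its starting point, is at most $Cc_0^2(1+n\Delta h^{2s+d})\le Cc_0^2\ell$.

In every case the perturbations have disjoint supports. The $j$th components of the parameters are therefore pairwise at distance at least $c\,c_0h^s$. Taking $c_0$ small proves the theorem. ∎
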